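\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{enumerate,booktabs,adjustbox}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question*}{Question}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tail}{tail}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rt}{root}
\DeclareMathOperator{\head}{head}
\DeclareMathOperator{\cl}{class}
\DeclareMathOperator{\piv}{piv}
\DeclareMathOperator{\est}{est}

\title{Fault-Tolerant Distance Oracles\\ with the Thorup--Zwick Trade-Off}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The distance oracle of Thorup and Zwick approximates all distances in an undirected $n$-vertex graph with stretch $2k-1$ in space $\Ot(n^{1+1/k})$, which is optimal under the girth conjecture. An \emph{$f$-fault-tolerant distance sensitivity oracle} ($f$-DSO) has to do the same after the removal of up to $f$ vertices and edges that are named in the query. Whether the optimal trade-off can be retained with fast queries has been open already for two edge failures.

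We show that it can be retained for every constant $f$. For each $k \ge 2$, we construct an $f$-DSO for graphs with polynomially bounded weights that has stretch $2k-1+\eps$, space $n^{1+1/k}(f\log n/\eps)^{O(f)}$, and query time $\Ot(f^4)$. We also obtain stretch exactly $2k-1$. The query time then stays $\Ot(f^4)$ if $k$ is even or the graph is unweighted, and is $\Ot(f^4+f^3n^{1/k})$ otherwise. In particular, stretch $3$ is possible in space $\Ot(n^{3/2})$ with polylogarithmic query time. The best earlier oracles with stretch $3+\eps$ and sublinear query time need space $n^{2-\Theta(1/f)}$ and handle only edge failures in unweighted graphs.

The results come from a black-box reduction that makes any static distance oracle or distance labeling scheme for undirected graphs fault-tolerant. It also gives fault-tolerant distance labels with stretch $2k-1$ and size $\Ot(n^{1/k})$ for constant $f$.
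\end{abstract}

\noindent\textbf{Keywords:} distance sensitivity oracles, distance labeling, vertex failures, black-box reductions

\section{Introduction}
\label{sec:intro}

A distance oracle replaces the distance matrix of a graph by a smaller data structure from which the entries can be recovered approximately. Thorup and Zwick~\cite{TZ05} showed that every undirected graph has an oracle with stretch $2k-1$, space $O(kn^{1+1/k})$, and query time $O(k)$. They also showed that any stretch below $2k+1$ requires $\Omega(n^{1+1/k})$ bits if the girth conjecture of Erd\H{o}s holds, as it does for $k\in\{1,2,3,5\}$. We ask how much of this trade-off is lost when a few parts of the graph may fail.

Let $G=(V,E)$ be an undirected graph with $n$ vertices and positive integer edge weights bounded by a polynomial in $n$. An \emph{$f$-fault-tolerant distance sensitivity oracle} ($f$-DSO) takes queries $(s,t,F)$, where $F\subseteq V\cup E$ has at most $f$ elements and $s,t\in V\setminus F$. It has \emph{stretch} $\sigma$ if its answer always lies between $d_{G-F}(s,t)$ and $\sigma\cdot d_{G-F}(s,t)$. An \emph{$f$-fault-tolerant distance labeling} is an $f$-DSO that consists of one label per vertex. A query may read only the labels of $s$ and $t$, of the failed vertices, and of the endpoints of the failed edges.

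For a single failure in an unweighted graph, Baswana and Khanna~\cite{BK13} came within a factor $1+\eps$ of the static stretch in space $\Ot(n^{1+1/k})$.\footnote{The notation $\Ot(\cdot)$ suppresses factors polylogarithmic in $n$. Sizes are counted in words. A word has $\Theta(\log n)$ bits, or as many as are needed to address the data structure.} Nothing comparable is known for two failures. The oracles of that size have stretch $(8k-2)(f+1)$~\cite{CLPR12} or $O(k^4)$~\cite{HLRS26} for edge failures and $O(k^6)$~\cite{Long26} for vertex failures, unless one accepts a query time that is at least linear. For stretch $3+\eps$, Bil\`o et al.~\cite{BCC24a} obtained space $\Ot(n^{2-\alpha/(f+1)})$ and query time $O(n^\alpha)$, where $0<\alpha<1/2$, for edge failures in unweighted graphs. They left three problems open: to make the query time polylogarithmic in truly subquadratic space, to reduce the space, and to allow weights. Long~\cite{Long26} names a trade-off analogous to that of Thorup and Zwick as the ideal goal for labels under vertex failures. This leads to the following question.

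\begin{question*}
Can distance oracles and distance labels tolerate any constant number of failures while keeping the stretch $2k-1$, the total size $\Ot(n^{1+1/k})$, and fast queries?
\end{question*}

Our main theorem gives a positive answer and solves the three problems of~\cite{BCC24a} at once. Table~\ref{tab:results} compares it with the literature.

\begin{restatable}{theorem}{thmmain}
\label{thm:main}
Let $f\ge 1$ and $2\le k\le\log_2 n$ be integers and let $0<\eps\le 1$.
\begin{enumerate}[(i)]
\item $G$ has an $f$-fault-tolerant distance labeling with stretch $2k-1+\eps$, label size $n^{1/k}(f\log n/\eps)^{O(f)}$, and query time $\Ot(f^4)$. This also holds for $k=1$.
\item $G$ has an $f$-fault-tolerant distance labeling with stretch $2k-1$, label size $n^{1/k}(f\log n)^{O(f)}$, and query time $\Ot(f^4+f^3n^{1/k})$.
\item If $k$ is even or $G$ is unweighted, then $G$ has an $f$-DSO with stretch $2k-1$, space $n^{1+1/k}(f\log n)^{O(f)}$, and query time $\Ot(f^4)$.
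\end{enumerate}
\end{restatable}

The preprocessing in all our theorems is randomized. With high probability, the resulting structure is correct for \emph{all} queries simultaneously, and it never underestimates a distance. The structures of Theorem~\ref{thm:main} are built in time polynomial in their size bounds.

For constant $f$ and $\eps$, the sizes match the static lower bound up to polylogarithmic factors. This is unconditional for stretch $3$ and $5$. For constant $\eps$, the overhead remains $n^{o(1)}$ as long as $f=o(\log n/\log\log n)$. We do not obtain a polynomial dependence of the space on $f$. Also, for odd $k$ in weighted graphs, we get either stretch exactly $2k-1$ or polylogarithmic query time, but not both.

\begin{table}[t]
\centering
\caption{Approximate distance sensitivity oracles for undirected graphs, with $f$, $k$, $\eps$, and the trade-off parameter $\alpha>0$ treated as constants. Rows marked $\ast$ are for unweighted graphs. The row marked $\dagger$ requires an even $k$ or an unweighted graph.}
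\label{tab:results}
\medskip
\begin{adjustbox}{max width=\textwidth}
\begin{tabular}{lllll}
\toprule
\bf Failures & \bf Stretch & \bf Space & \bf Query time & \bf Ref.\\
\midrule
$1$ vertex$^\ast$ & $2k-1+\eps$ & $\Ot(n^{1+1/k})$ & $O(1)$ & \cite{BK13}\\
$f$ edges & $1+\eps$ & $\Ot(n^2)$ & $\Ot(1)$ & \cite{CCFK17}\\
$f$ edges$^\ast$ & $3+\eps$ & $\Ot(n^{2-\alpha/(f+1)})$ & $O(n^\alpha)$ & \cite{BCC24a}\\
$f$ edges & $2k-1$ & $n^{1+1/k+\alpha+o(1)}$ & $\Ot(n^{1+\frac1k-\frac{\alpha}{k(f+1)}})$ & \cite{BCC23c}\\
$f$ edges & $(8k-2)(f+1)$ & $\Ot(n^{1+1/k})$ & $\Ot(1)$ & \cite{CLPR12}\\
$f$ edges & $O(k^4)$ & $\Ot(n^{1+1/k})$ & $\Ot(n^{1/k})$ & \cite{HLRS26}\\
$f$ vertices & $1+\eps$ & $\Ot(n^{2+\alpha})$ & $\Ot(1)$ & \cite{DGR21}\\
$f$ vertices & $O(k^6)$ & $\Ot(n^{1+1/k})$ & $\Ot(n^{1/k})$ & \cite{Long26}\\
\midrule
$f$ vertices and edges & $2k-1+\eps$ & $\Ot(n^{1+1/k})$ & $\Ot(1)$ & Theorem~\ref{thm:main}(i)\\
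$f$ vertices and edges & $2k-1$ & $\Ot(n^{1+1/k})$ & $\Ot(n^{1/k})$ & Theorem~\ref{thm:main}(ii)\\
$f$ vertices and edges$^\dagger$ & $2k-1$ & $\Ot(n^{1+1/k})$ & $\Ot(1)$ & Theorem~\ref{thm:main}(iii)\\
\bottomrule
\end{tabular}
\end{adjustbox}
\end{table}

Our reduction has a parallel in the $ST$-diameter oracles of Bil\`o, Choudhary, Cohen, Friedrich, Krogmann, and Schirneck~\cite{STdiam}. Failures cut a shortest-path tree into pieces, and each piece can be represented by its root at an additive cost of at most the height of the tree. A black box then needs to be consulted only at these few roots. In~\cite{STdiam}, the black box is itself fault-tolerant. We work with shallow trees and show that a \emph{static} black box is then enough.

\begin{restatable}{theorem}{thmreduction}
\label{thm:reduction}
Suppose that every subgraph of $G$ has a distance oracle with stretch $\sigma$, space $\mathtt S$, query time $\mathtt Q$, and preprocessing time $\mathtt P$. For all $f\ge1$ and $0<\eps\le1$, there is an \emph{overhead} $N=(f\log n/\eps)^{O(f)}$ such that $G$ has an $f$-DSO with stretch $(1+\eps)\sigma$, space $N(\mathtt S+n)$, query time $O(f^3(f+\mathtt Q)\log^4 n)$, and preprocessing time $\poly(N,n,\mathtt P)$. If the static oracles are labelings with label size $\mathtt B$, then the $f$-DSO can be made a labeling with label size $N\mathtt B$.
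\end{restatable}

The static oracle is only ever built on subgraphs, so special graph classes keep their advantages. For example, for fixed $r$ and $\eps$, the $K_r$-minor-free graphs have oracles with stretch $1+\eps$, linear space, and constant query time~\cite{CCLMST24}. For every fixed $f$, they therefore have $f$-DSOs with stretch $1+\eps$, space $\Ot(n)$, and query time $O(\log^4 n)$.

The error of the reduction can be charged to the light edges of the shortest path alone. It disappears if the static oracle does slightly better than its nominal stretch on those edges. For a path $R$ of weight $w(R)$, let $\tail_\kappa(R)$ be the weight that remains after discarding its $\kappa$ heaviest edges. We say that an oracle with stretch $\sigma$ has \emph{slack} $(\gamma,\kappa)$, where $0<\gamma\le1$ and $\kappa\ge1$ is an integer, if its estimate for any pair $u,v$ is at most
\[
\sigma\cdot w(R)-\gamma\cdot\tail_\kappa(R)\qquad\text{for every $u$-$v$-path $R$.}
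\]

\begin{restatable}{theorem}{thmlossless}
\label{thm:lossless}
If the static oracles in Theorem~\ref{thm:reduction} have slack $(\gamma,\kappa)$, then the conclusions of that theorem hold with stretch $\sigma$ and overhead $N=(f\kappa\sigma\log n/\gamma)^{O(f)}$.
\end{restatable}

\paragraph{Outline.}
The rest of this section discusses earlier results and the origin of our tools. Section~\ref{sec:prelim} contains notation and a hitting set lemma. Theorems~\ref{thm:reduction} and~\ref{thm:lossless} are proved in Sections~\ref{sec:reduction} and~\ref{sec:lossless}. Section~\ref{sec:tz} constructs static oracles with slack and derives Theorem~\ref{thm:main}.

\subsection{Related Work on Distance Sensitivity Oracles}

Chechik, Cohen, Fiat, and Kaplan~\cite{CCFK17} achieved stretch $1+\eps$ under $f$ edge failures in space $n^2(\log n/\eps)^{O(f)}$. Duan, Gu, and Ren~\cite{DGR21} extended this to vertex failures with an additional factor $n^\alpha$ in the space, for any constant $\alpha>0$. For constant $f$, the case $k=1$ of Theorem~\ref{thm:main}(i) removes that factor.

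Below quadratic space, the oracle in~\cite{BCC23c} has stretch $2k-1$ but at least linear query time. The work closest to Theorem~\ref{thm:reduction} is by Bil\`o, Chechik, Choudhary, Cohen, Friedrich, and Schirneck~\cite{BCC24b}. They generalized~\cite{BCC24a} to a reduction from path-reporting static oracles, which also preserves an additive stretch. It applies to edge failures in unweighted graphs. Its space contains a term of order $n^2/L$ and its query time a factor $L^{f-1}$, for a parameter $L$. Sublinear query time thus forces space $n^{2-O(1/f)}$, however small the static oracle is.

The oracles of Chechik, Langberg, Peleg, and Roditty~\cite{CLPR12}, of Haeupler, Long, Roeyskoe, and Saranurak~\cite{HLRS26}, and of Long~\cite{Long26} have a larger stretch than ours. Their size is polynomial in $f$, so they remain preferable when there are many failures.

\subsection{Fault-Tolerant Distance Labels}

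For edge failures, labels of size $\poly(f)\cdot\Ot(n^{1/k})$ are known with stretch $(8k-2)(f+1)$, due to Dory and Parter~\cite{DP21}, and with stretch $O(k^4)$~\cite{HLRS26}. The first non-trivial labels for vertex failures in general graphs are those of Long~\cite{Long26}. They have stretch $O(k^6)$ and size $f^3n^{1/k}\log^{O(k)}n$. In planar graphs, Abraham, Chechik, and Gavoille~\cite{ACG12} obtained stretch $1+\eps$ with polylogarithmic labels.

\subsection{Related Techniques}

Weimann and Yuster~\cite{WY13} covered all replacement paths with few edges by a small family of subgraphs. Karthik and Parter~\cite{KP21} built such families from hash functions, including residues modulo primes. We hash trees and heavy paths instead of edges, which removes the restriction on the number of edges. Heavy paths~\cite{ST83} have been used against one or two vertex failures in~\cite{BK13,PP22}. Assembling the answer in a small auxiliary graph follows~\cite{CCFK17}, and treating the topmost failure of a hierarchy first has a counterpart in~\cite{DGR21}. Our forests are strong sparse partitions in the sense of Filtser~\cite{Fil20}, and they are built by shifted clustering~\cite{MPX13}. The static oracles in Section~\ref{sec:tz} adapt constructions from~\cite{TZ05,AGH12,PRT12}. What we add to those is the analysis in terms of slack.

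\section{Preliminaries}
\label{sec:prelim}

The graph $G$ is simple, its vertex set is $V=\{1,\dots,n\}$ with $n\ge4$, and its weights are integers in $[1,W]$ with $W=\poly(n)$. We put $\ell=\lceil\log_2 n\rceil$. Paths are simple. Distances between different components are infinite, and so is the distance to the empty set. The notation $w(\cdot)$ and $\tail_h(\cdot)$ is also used for edge sets, and $\tail_0=w$. Observe that $\tail_h$ is monotone under inclusion, and that any set of at most $h$ edges of $R$ has weight at most $w(R)-\tail_h(R)$. Static dictionaries take linear space and have constant worst-case query time~\cite{HMP01}.

The difference of two distinct vertices has at most $\ell$ prime divisors. Hence \emph{two distinct vertices are congruent modulo at most $\ell$ primes}. We also need the following standard form of the hierarchy of Thorup and Zwick~\cite{TZ05}.

\begin{lemma}
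\label{lem:hierarchy}
Let $H$ be a weighted graph with at most $n$ vertices, $C\subseteq V(H)$, and $K>2\ell$ an integer. In polynomial time, one can compute sets $C=A_0\supseteq A_1\supseteq\cdots$ and, for every vertex $x$, sets $N_j(x)\subseteq A_j$ of size at most $K$ with the following properties.
\begin{enumerate}[(i)]
\item $|A_{j+1}|\le(2\ell/K)\,|A_j|$, and $A_{j+1}=\emptyset$ if $|A_j|\le K$.
\item If $c\in A_j\setminus N_j(x)$, then $d_H(x,A_{j+1})\le d_H(x,c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $|A_j|\le K$, let $N_j(x)=A_j$ and $A_{j+1}=\emptyset$. Otherwise, let $N_j(x)$ consist of $K$ vertices of $A_j$ nearest to $x$, and let $A_{j+1}$ be a greedy hitting set of all the sets $N_j(x)$. Each greedy step hits at least a $K/|A_j|$ fraction of the remaining sets. There are thus at most $1+(|A_j|/K)\ln n\le2\ell|A_j|/K$ steps. Property~(ii) holds since $A_{j+1}$ meets $N_j(x)$.
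\end{proof}

\section{Sensitivity Oracles from Static Oracles}
\label{sec:reduction}

\thmreduction*

The plan is as follows. We cover the graph by shallow trees and delete a hash class of their heavy paths that contains a failure. We repeat this in the remaining graph until no failure is left. Only a few graphs can arise in this way, so static oracles for all of them can be built in advance. The deletions may destroy the shortest path in $G-F$. We show, however, that a slightly longer path avoids all deleted heavy paths except those that contain $s$, $t$, or a vertex involved in a failure. These exceptional paths fall into $O(f\log n)$ intact pieces, and the static oracles are queried only at the topmost vertices of the pieces.

\paragraph{Forests.}
The trees come from the next lemma, whose proof is deferred to Section~\ref{sec:forests}.

\begin{lemma}
\label{lem:forest}
For every induced subgraph $G'$ of $G$ and every $\Delta>0$, one can deterministically compute in polynomial time a rooted spanning forest $\cT(G')$ of $G'$ with two properties. Every path from a vertex to its root has weight at most $\Delta$. Every ball of radius $\Delta/(3\ell)$ in $G'$ meets at most $4\ell^2$ of the trees.
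\end{lemma}

In such a forest, each inner vertex selects one child with a largest subtree. The edge to this child is \emph{heavy}, and all other forest edges are \emph{light}. The heavy edges partition the vertices into \emph{heavy paths}, some of which are single vertices. Let $\rt(x)$ be the root of the tree of $x$, and let $\rank(x)\le\ell$ be the number of light edges between $x$ and $\rt(x)$. Every ancestor of $x$ lies on the heavy path of $x$ or has a smaller rank.

Number the vertices of each heavy path $0,1,2,\dots$ from the top. For $0\le a\le\ell$, group them by the value $\lfloor i/2^a\rfloor$ of their number $i$. The groups are subpaths, called the \emph{intervals of level $a$}. The \emph{head} of an interval is its topmost vertex, and $\head_a(x)$ is the head of the level-$a$ interval that contains $x$. Thus $\head_0(x)=x$, while $\head_\ell(x)$ identifies the heavy path of $x$. An interval of level $a<\ell$ is contained in a \emph{parent} interval of level $a+1$ and has at most one \emph{sibling}.

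\paragraph{Parameters.}
The construction has an extra integer parameter $h\ge0$. It is $0$ for Theorem~\ref{thm:reduction} and positive in Section~\ref{sec:lossless}. Put
\[
\varphi=2f+2,\qquad \mu=\varphi(\ell+1),\qquad L=\big\lceil4\ell^2(h+43\varphi\ell/\eps)\big\rceil+2,
\]
and let $\cP$ be the set of the first $2\varphi\ell L$ primes. A \emph{scale} is a number $\Delta\in\{\frac12,1,2,4,\dots\}$ with $\Delta\le nW$. A \emph{configuration} consists of a scale and a sequence $(p_1,\dots,p_\varphi)\in\cP^\varphi$. The preprocessing draws $\Theta(f\log n)$ sequences independently and uniformly at random and combines each with every scale.

\subsection{Query Algorithm}
\label{sec:query}

Consider a query $(s,t,F)$, where we may assume $s\ne t$. Let $U$ consist of $s$, $t$, the failed vertices, and both endpoints of every failed edge. Then $|U|\le\varphi$, and any subgraph that avoids $U$ is contained in $G-F$. The oracle computes one estimate for each sampled configuration and returns the smallest. We describe the four steps for a fixed configuration, whose scale is used in all forests. Their implementation follows in Section~\ref{sec:structure}.

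\paragraph{Step 1: Peeling.}
Let $G_0=G$. Round $j\ge1$ takes place if $G_{j-1}$ still contains a vertex of $U$. Ranks, roots, and heads in this round refer to $\cT(G_{j-1})$. The \emph{signature} of a vertex $x$ of $G_{j-1}$ is
\[
\big(\rank(x),\ \rt(x)\bmod p_j,\ \head_\ell(x)\bmod p_j\big).
\]
The \emph{anchor} $u_j$ is a vertex of minimum rank in $U\cap V(G_{j-1})$, with ties going to the smallest vertex. Let $Z_j$ be the set of vertices that have the same signature as $u_j$, and let $G_j=G_{j-1}-Z_j$. Every round removes its anchor. So the process ends after $g\le\varphi$ rounds with a graph $G_g$ that avoids $U$.

Each $Z_j$ is a union of heavy paths of $\cT(G_{j-1})$. Those among them that contain a vertex of $U$ are the \emph{dirty paths} of round $j$. Over all rounds, there are at most $\varphi$ dirty paths. They are pairwise vertex-disjoint, they cover $U$, and each has weight at most $\Delta$.

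\paragraph{Step 2: Blocks.}
A \emph{block} is an interval of a dirty path that is of one of two kinds:
\begin{itemize}
\item an interval that avoids $U$ but whose parent does not;
\item a level-$0$ interval $\{u\}$ with $u\in U\setminus F$.
\end{itemize}
The blocks partition the non-failed vertices of the dirty paths, and $\{s\}$ and $\{t\}$ are blocks. A block of the first kind is the sibling of an interval that contains a vertex of $U$. Hence there are at most $\varphi\ell+\varphi=\mu$ blocks.

\paragraph{Step 3: Restoring two blocks.}
Let $X$ be a block of level $a$ with head $z$ on a dirty path of round $j$. For every $u\in(U\cap Z_j)\setminus X$, we have $\head_a(u)\ne z$ in $\cT(G_{j-1})$. Let $q$ be the smallest prime modulo which none of these heads is congruent to $z$. It is among the first $\varphi\ell+1$ primes and so belongs to $\cP$. The \emph{tag} of $X$ is $(j,a,q,z\bmod q)$, and we define
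\[
\cl(X)=\{x\in Z_j : \head_a(x)\equiv z \pmod q\}.
\]
This set is disjoint from $V(G_g)$, and it satisfies
\begin{equation}
\label{eq:class}
X\subseteq\cl(X)\qquad\text{and}\qquad\cl(X)\cap U\subseteq X.
\end{equation}
For distinct blocks $X$ and $Y$, let $H(X,Y)$ be the subgraph of $G$ induced by $V(G_g)\cup\cl(X)\cup\cl(Y)$, with one modification. If the heads of $X$ and $Y$ are joined by a failed edge, we remove all edges that have one endpoint in $\cl(X)$ and the other in $\cl(Y)$.

\paragraph{Step 4: The estimate.}
Form the complete graph on the blocks. The weight of the edge $\{X,Y\}$ is the answer of the static oracle of $H(X,Y)$ for the heads of $X$ and $Y$. The estimate of the configuration is the distance from $\{s\}$ to $\{t\}$ in this \emph{block graph}.

\begin{lemma}
\label{lem:sound}
The estimate of every configuration is at least $d_{G-F}(s,t)$.
\end{lemma}

\begin{proof}
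By~\eqref{eq:class}, a vertex $u\in U$ belongs to $H(X,Y)$ only if $X$ or $Y$ is the block $\{u\}$, and then $u$ has not failed. Both endpoints of a failed edge are in $U$. If both belong to $H(X,Y)$, they are thus the heads of $X$ and $Y$, and the edge was removed. This shows $H(X,Y)\subseteq G-F$. Every edge of the block graph therefore weighs at least the distance in $G-F$ between the two heads. The triangle inequality completes the proof.
\end{proof}

\subsection{Rerouting a Shortest Path}
\label{sec:rerouting}

For the upper bound, suppose that $s$ and $t$ are connected in $G-F$. Fix a shortest $s$-$t$-path $P$ in $G-F$ and let $\tau=\tail_h(P)$. If $\eps\tau\ge5\varphi$, let $\Delta\ge1$ be the largest power of two with $5\varphi\Delta\le\eps\tau$. Otherwise, let $\Delta=\frac12$. In both cases, $\Delta$ is a scale and
\begin{equation}
\label{eq:scale}
\tau\le10\varphi\Delta/\eps .
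\end{equation}
In this subsection, we consider the configuration with this scale and a uniformly random sequence of primes.

A \emph{segment} is a component of $Q-U$ for a dirty path $Q$. There are at most $2\varphi$ segments. They are vertex-disjoint paths in $G-F$ of total weight at most $\varphi\Delta$. A path $R$ \emph{respects} a path $X$ if $V(R)\cap V(X)$ is empty or is the vertex set of a common subpath of $R$ and $X$. A \emph{forest edge} is an edge of one of $\cT(G_0),\dots,\cT(G_{g-1})$. The next lemma is the core of the reduction.

\begin{lemma}
\label{lem:reroute}
With probability at least $1/2$, there is an $s$-$t$-path $P^*$ in $G-F$ such that
\begin{enumerate}[(a)]
\item every vertex of $P^*$ lies in $G_g$ or on a dirty path;
\item $P^*$ respects every segment;
\item the edges of $P^*$ outside of $P$ are forest edges of total weight at most $3\varphi\Delta$.
\end{enumerate}
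\end{lemma}

\begin{proof}
In each round, we declare some primes to be \emph{bad}. As long as no bad prime has been drawn, we construct $s$-$t$-paths $P=P_0,P_1,\dots$ in $G-F$. The path $P_j$ depends only on the query and on $p_1,\dots,p_j$, and it has the following properties.
\begin{enumerate}
\item[(a$_j$)] Every vertex of $P_j$ lies in $G_j$ or on a dirty path of the first $j$ rounds.
\item[(b$_j$)] $P_j$ respects all segments of the first $j$ rounds.
\item[(c$_j$)] Every edge of $P_j$ belongs to $P$, to a segment of the first $j$ rounds, or to one of at most $j$ \emph{shortcuts}. These are paths of forest edges, each of weight at most $2\Delta$.
\end{enumerate}
The properties hold for $j=0$. By (c$_j$), the edges of $P_j$ outside of $P$ weigh at most $\varphi\Delta+2j\Delta\le3\varphi\Delta$. So we can take $P^*=P_g$ in the end.

Suppose that $P_{j-1}$ is given and that round $j$ takes place. The forest $\cT(G_{j-1})$ and the anchor $u_j$ do not depend on $p_j$. Let $T$ be the tree that contains $u_j$, and let $\lambda=\rank(u_j)$.

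\emph{The path meets few trees.}
By (a$_{j-1}$), each vertex of $P_{j-1}$ outside of $G_{j-1}$ belongs to $U$ or to a segment of an earlier round. By (b$_{j-1}$), these vertices form at most $3\varphi$ subpaths. Delete them, and delete those edges that are among the $h$ heaviest edges of $P$. At most $3\varphi+h+1$ paths remain. They lie in $G_{j-1}$ and have total weight at most $\tau+3\varphi\Delta$. Let $\delta=\Delta/(3\ell)$. The vertices of a path of weight $D$ can be covered by $\lfloor D/\delta\rfloor+1$ balls of radius $\delta$. By~\eqref{eq:scale}, the number of balls in $G_{j-1}$ needed for all remaining paths is at most
\[
3\varphi+h+1+3\ell\,(10\varphi/\eps+3\varphi)\le h+43\varphi\ell/\eps .
\]
By Lemma~\ref{lem:forest}, $P_{j-1}$ thus meets at most $L-2$ trees of $\cT(G_{j-1})$.

\emph{A shortcut in $T$.}
The path may still meet many heavy paths of rank $\lambda$ in $T$. Call a vertex of $T$ \emph{safe} if it has rank $\lambda$ and its heavy path avoids $U$. An ancestor of a safe vertex lies on the same heavy path or has rank less than $\lambda$. No vertex of $U\cap V(G_{j-1})$ has rank less than $\lambda$, by the choice of the anchor. Hence the path from a safe vertex to the root of $T$ avoids $U$.

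If $P_{j-1}$ has no safe vertex, let $P'=P_{j-1}$. Otherwise, let $x$ and $y$ be its first and last safe vertex, and obtain the walk $P'$ by replacing the part between them by the $x$-$y$-path in $T$. This shortcut is contained in the union of the root paths of $x$ and $y$. So it avoids $U$ and weighs at most $2\Delta$. Thus $P'$ is an $s$-$t$-walk in $G-F$, and all its safe vertices lie on the heavy paths of $x$ and $y$.

\emph{Bad primes.}
Collect the roots of all trees other than $T$ that are met by $P_{j-1}$. If $x$ and $y$ exist, also collect $\head_\ell(x)$ and $\head_\ell(y)$. These two heads differ from $\head_\ell(u_j)$ since $x$ and $y$ are safe. A prime is bad if, modulo that prime, a collected root is congruent to $\rt(u_j)$ or a collected head is congruent to $\head_\ell(u_j)$. At most $L$ pairs of distinct vertices are compared, so there are at most $\ell L$ bad primes. They are determined by $p_1,\dots,p_{j-1}$. Hence $p_j$ is bad with conditional probability at most $1/(2\varphi)$.

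Suppose that $p_j$ is not bad, and let $z$ be a vertex of $P'$ in $Z_j$. It has the signature of $u_j$. The first entry shows that $z$ has rank $\lambda$, the second that it lies in $T$, and the third that it is not safe. So its heavy path contains a vertex of $U$ and is dirty. Every vertex of $P'$ outside of $G_{j-1}$ belongs to $P_{j-1}$. It follows that the walk $P'$ satisfies (a$_j$).

\emph{Restoring property (b$_j$).}
Take the union of $P'$ and all segments of the first $j$ rounds, and contract each segment to one node. Note that $s$ and $t$ lie in no segment. Choose an $s$-$t$-path in the contracted graph by some fixed rule. Expand each contracted node on it to the subpath of the segment between the vertices at which the path enters and leaves. The result $P_j$ is a path in $G-F$ that satisfies (a$_j$), (b$_j$), and (c$_j$).

There are at most $\varphi$ rounds, so with probability at least $1/2$ no bad prime is drawn.
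\end{proof}

We now cut $P^*$ at the blocks and move the cutting points to the heads.

\begin{lemma}
\label{lem:split}
If the path $P^*$ of Lemma~\ref{lem:reroute} exists, then there are distinct blocks $\{s\}=X_0,X_1,\dots,X_r=\{t\}$, where $r<\mu$, and the following objects for $1\le i\le r$:
\begin{itemize}
\item a path $R_i$ in $H(X_{i-1},X_i)$ between the heads of $X_{i-1}$ and $X_i$;
\item an edge set $E_i\subseteq E(R_i)\cap E(P)$.
\end{itemize}
The sets $E_i$ are pairwise disjoint, and
\begin{equation}
\label{eq:split}
\sum_{i=1}^r w(R_i)\le\sum_{i=1}^r w(E_i)+\eps\tau .
\end{equation}
\end{lemma}

\begin{proof}
Each block is a single vertex or a subpath of a segment. So $P^*$ respects all blocks. Let $X_0,\dots,X_r$ be the blocks that it meets, in this order. Let $\Lambda_i$ be the subpath of $P^*$ from its last vertex in $X_{i-1}$ to its first vertex in $X_i$. The inner vertices of $\Lambda_i$ have not failed and lie in no block. By property~(a), they belong to $G_g$. Extend $\Lambda_i$ inside $X_{i-1}$ and inside $X_i$ to the two heads, and call the result $R_i$. Let $E_i=E(\Lambda_i)\cap E(P)$. These sets are disjoint since the $\Lambda_i$ are edge-disjoint.

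All vertices of $R_i$ belong to $H(X_{i-1},X_i)$. An edge of $R_i$ could only be missing if the two heads are joined by a failed edge. In that case, both blocks are single vertices and $R_i=\Lambda_i$. This path does not use the failed edge, so each of its edges has an endpoint in $G_g$. No such edge is removed in Step~3.

An edge of $R_i$ outside of $E_i$ is an edge of $\Lambda_i$ outside of $P$ or an edge of a block. Summed over all $i$, the former weigh at most $3\varphi\Delta$ by property~(c). The latter weigh at most $2\varphi\Delta$, because each block is used by at most two of the $R_i$. If $\Delta\ge1$, the total is at most $5\varphi\Delta\le\eps\tau$. If $\Delta=\frac12$, the total is $0$. Indeed, all these edges are forest edges, and a tree of height less than $1$ has no edges.
\end{proof}

There are only $n^{O(f)}$ queries, and we fix one path $P$ for each. As $\Theta(f\log n)$ independent sequences are sampled, a union bound gives the following statement with high probability.
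\begin{equation}
\label{eq:whp}
\parbox{0.86\textwidth}{For every query with $0<d_{G-F}(s,t)<\infty$, the conclusion of Lemma~\ref{lem:split} holds in at least one sampled configuration.}
\end{equation}
The estimate of that configuration is at most $\sigma\sum_i w(R_i)\le\sigma\,(w(P)+\eps\tau)\le(1+\eps)\sigma\cdot d_{G-F}(s,t)$. Together with Lemma~\ref{lem:sound}, this proves the stretch in Theorem~\ref{thm:reduction}.

\subsection{The Data Structure}
\label{sec:structure}

Within a configuration, the sets $Z_1,\dots,Z_j$ and the graph $G_j$ depend on the query only through the signatures of the first $j$ anchors. The graph $H(X,Y)$ is determined by the $g$ signatures, the two tags, and one bit that tells whether edges are removed. We call these data, together with the configuration, a \emph{key}. Let $\bar p$ be the largest prime in $\cP$. It is polynomial in $f+h$, $\ell$, and $1/\eps$. There are at most $(\ell+1)\bar p^{\,2}$ signatures and at most $\mu\bar p^{\,2}$ tags. Even if all $O(|\cP|^\varphi\log n)$ configurations are counted, the number of keys is only
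\[
N_0=\big((f+h)\log n/\eps\big)^{O(f)}.
\]

For every key of a sampled configuration, we build the static oracle of the subgraph that the key describes. The subgraph itself is discarded. We also go through all sequences of fewer than $\varphi$ signatures and compute the forest of the graph that remains after the corresponding rounds. Each vertex $x$ of this graph receives a \emph{record}. It holds $\rank(x)$, $\rt(x)$, the heads of the $\ell+1$ intervals that contain $x$, and the heads of their siblings. Oracles and records are kept in nested arrays indexed by the entries of the key, so any of them is found in time $O(f)$. The space is $O(N_0(\mathtt S+n\ell))$, and the preprocessing time is $\poly(N_0,n,\mathtt P)$.

Steps 1 to 3 need only $F$ and the records of the vertices in $U$. The signatures of these vertices determine the anchors and the sets $U\cap Z_j$. The candidates for blocks of the first kind are the at most $\varphi\ell$ recorded siblings. A level-$a$ candidate of round $j$ avoids $U$ if and only if its head differs from $\head_a(u)$ for all $u\in U\cap Z_j$. The tag of a block is found by testing $\varphi\ell+1$ primes against at most $\varphi$ heads. All this takes time $O(f^3\ell^2)$. Step~4 spends time $O(f+\mathtt Q)$ on each of the $O(\mu^2)$ pairs of blocks and then runs Dijkstra's algorithm. Over the $O(f\log^2n)$ sampled configurations, the query time is $O(f^3(f+\mathtt Q)\log^4n)$.

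Now suppose that the static oracles are labelings. The label of $x$ contains $\cP$, the sampled configurations, and all records of $x$. For each head named in these records, it also contains the static labels of that head in all the subgraphs to which the head belongs. The size is $O(\ell N_0^2\,\mathtt B)$. The head of every block is named in a record of some vertex of $U$. Hence the labels of $U$ suffice to answer the query in the same time. Taking $N=O(\ell N_0^2)$ gives all bounds of Theorem~\ref{thm:reduction}.

Randomness serves only to speed up the query. Using all configurations makes the reduction deterministic, with the same space bounds and query time $N^{O(1)}\mathtt Q$.

\subsection{Constructing the Forests}
\label{sec:forests}

Filtser~\cite{Fil20} obtained partitions with better parameters than those of Lemma~\ref{lem:forest} from random shifts. The bounds we need have a short deterministic proof.

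\begin{proof}[Proof of Lemma~\ref{lem:forest}]
Write $d$ for $d_{G'}$ and let $\delta=\Delta/(3\ell)$. Apply Lemma~\ref{lem:hierarchy} to $G'$ with $C=V(G')$ and $K=4\ell$. The sets shrink by half in each step, so $|A_{\ell-1}|\le2$ and $A_\ell=\emptyset$. Give each $c\in A_j\setminus A_{j+1}$ the shift $\rho(c)=3\delta j\le\Delta$. Assign each vertex $x$ to the center $c\in V(G')$ that minimizes $d(x,c)-\rho(c)$, with ties going to the smallest $c$.

Let $x$ be assigned to $c$. Comparing $c$ with the candidate $x$ shows $d(x,c)\le\rho(c)\le\Delta$. Every vertex $y$ on a shortest $x$-$c$-path is also assigned to $c$, since a center that $y$ prefers to $c$ would be preferred by $x$ as well. The vertices assigned to $c$ are thus spanned by a shortest-path tree with root $c$ and height at most $\Delta$. These trees form $\cT(G')$.

Let $d(x,y)\le\delta$, and let $y$ be assigned to $c\in A_j\setminus A_{j+1}$. For every vertex $c'$,
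\[
d(x,c)-\rho(c)\le d(y,c)-\rho(c)+\delta\le d(y,c')-\rho(c')+\delta\le d(x,c')-\rho(c')+2\delta .
\]
If $c\notin N_j(x)$, then some $c'\in A_{j+1}$ has $d(x,c')\le d(x,c)<\infty$ and $\rho(c')\ge\rho(c)+3\delta$. This contradicts the inequality. So every tree that meets the ball around $x$ has its root in $N_0(x)\cup\dots\cup N_{\ell-1}(x)$, a set of size at most $4\ell^2$.
\end{proof}

\section{Sensitivity Oracles without Loss in Stretch}
\label{sec:lossless}

A static oracle with slack saves on all but $\kappa$ edges of each path $R_i$. Fewer than $\mu$ such paths occur, so at most $\kappa\mu$ edges are without savings. We choose $h$ so that the error in~\eqref{eq:split} does not depend on these edges.

\thmlossless*

\begin{proof}
Use the construction of Section~\ref{sec:reduction} with $h=\kappa\mu$ and $\eps=\gamma/\sigma$. The bounds on the overhead and the query time follow from Section~\ref{sec:structure}, and Lemma~\ref{lem:sound} rules out underestimates.

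Take a query and a configuration as in~\eqref{eq:whp}. Let $E'$ consist of the $\kappa$ heaviest edges of each $E_i$, or of all its edges if there are fewer. This is a set of at most $h$ edges of $P$, so $w(E')\le w(P)-\tau$. Put $\omega=\sum_i w(E_i)$. Since the $E_i$ are disjoint subsets of $E(P)$, we have $\omega\le w(P)$ and
\[
\sum_i\tail_\kappa(R_i)\ge\sum_i\tail_\kappa(E_i)=\omega-w(E').
\]
By the slack and by~\eqref{eq:split}, the estimate of the configuration is at most
\begin{align*}
\sum_i\big(\sigma\, w(R_i)-\gamma\tail_\kappa(R_i)\big)
&\le\sigma(\omega+\eps\tau)-\gamma\big(\omega-w(E')\big)\\
&=(\sigma-\gamma)\,\omega+\gamma\big(w(E')+\tau\big)\\
&\le(\sigma-\gamma)\,w(P)+\gamma\, w(P)=\sigma\cdot d_{G-F}(s,t).\qedhere
\end{align*}
\end{proof}

\section{The Thorup--Zwick Trade-Off}
\label{sec:tz}

\thmmain*

It remains to supply the static oracles. Let $H$ be a subgraph of $G$ and write $d$ for $d_H$. We may assume that $H$ is connected and has vertex set $V$. Otherwise, add the missing vertices, let each vertex store the name of its component, and join the components by unit-weight bridges. This changes no finite distance. Queries with $u=v$ are answered with $0$.

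Consider a hierarchy from Lemma~\ref{lem:hierarchy}. If $A_j\neq\emptyset$, let the \emph{pivot} $\piv_j(x)$ be a vertex of $A_j$ nearest to $x$. To \emph{store level $j$} means that each vertex $x$ keeps $\piv_j(x)$ and a dictionary of $N_j(x)$, together with their distances from $x$. Define $\est(u,v)$ as the minimum of $d(x,\piv_j(x))+d(\piv_j(x),y)$ over all stored levels $j$ and both orders $(x,y)$ of $u,v$ for which $\piv_j(x)\in N_j(y)$. It is at least $d(u,v)$ and takes constant time per level to compute. The following lemma is the usual step in the analysis of~\cite{TZ05}.

\begin{lemma}
\label{lem:swap}
Let $\{x,y\}=\{u,v\}$, $d(u,v)\le D$, and $d(x,A_j)\le\rho<\infty$ for a stored level $j$. Then $\est(u,v)\le2\rho+D$ or $d(y,A_{j+1})\le\rho+D$.
\end{lemma}

\begin{proof}
The vertex $c=\piv_j(x)$ has $d(y,c)\le\rho+D$. If $c\in N_j(y)$, the first alternative holds. Otherwise, Lemma~\ref{lem:hierarchy}(ii) gives the second.
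\end{proof}

\subsection{Distance Labels}

The labels of Thorup and Zwick have slack if the decoder intersects the two lowest-level sets. Agarwal, Godfrey, and Har-Peled~\cite{AGH12} used such intersections to lower the stretch in sparse graphs.

\begin{lemma}
\label{lem:labels}
For $1\le k\le\log_2 n$, the graph $H$ has a distance labeling with stretch $2k-1$, label size $\Ot(n^{1/k})$, and query time $O(k)$. If $k\ge2$, the same labels give slack $(1,1)$ with query time $\Ot(n^{1/k})$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:hierarchy} with $C=V$ and $K=\lceil2\ell n^{1/k}\rceil$. Then $|A_{k-1}|\le n^{1/k}\le K$, so $A_k=\emptyset$. The labels store the levels $0,\dots,k-1$. Let $R$ be a $u$-$v$-path of weight $D$. Apply Lemma~\ref{lem:swap} repeatedly, starting from $d(u,A_0)=0$. The second alternative is impossible for $j=k-1$. Hence $\est(u,v)\le2(k-1)D+D$.

The slower decoder returns the minimum of $\est(u,v)$ and all values $d(u,c)+d(c,v)$ with $c\in N_0(u)\cap N_0(v)$. Let $M$ be the largest edge weight on $R$, and let $c$ be a vertex of $R$ closest to its midpoint. Both $d(u,c)$ and $d(v,c)$ are at most $(D+M)/2$. If $c\in N_0(u)\cap N_0(v)$, the answer is at most $D$. Otherwise, some $x\in\{u,v\}$ has $d(x,A_1)\le(D+M)/2$. Applying Lemma~\ref{lem:swap} from there gives
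\[
\est(u,v)\le2\Big(\frac{D+M}{2}+(k-2)D\Big)+D=(2k-2)D+M .
\]
In both cases, the answer is at most $(2k-2)D+M=(2k-1)D-\tail_1(R)$.
\end{proof}

Part~(i) of Theorem~\ref{thm:main} follows from the fast decoder and Theorem~\ref{thm:reduction}, with $\eps/(2k-1)$ in place of $\eps$. Part~(ii) follows from the slower decoder and Theorem~\ref{thm:lossless}. The dependence on $k$ is absorbed in both cases since $k\le\log_2 n$.

\subsection{An Oracle with Polylogarithmic Query Time}

For part~(iii), we precompute the intersections. We follow P\u{a}tra\c{s}cu, Roditty, and Thorup~\cite{PRT12}, who used balls of many different sizes to obtain fractional stretches in sparse graphs. With logarithmically many sizes, the method costs only polylogarithmic factors in space. On graphs of any density, it still gives slack.

\begin{lemma}
\label{lem:oracle}
Let $2\le k\le\log_2n$ and $\kappa=\lceil\ell/k\rceil$. If $k$ is even or $H$ is unweighted, then $H$ has a distance oracle with stretch $2k-1$, slack $(\frac{2}{\kappa+1},\kappa)$, space $\Ot(n^{1+1/k})$, and query time $O(\log n)$.
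\end{lemma}

\begin{proof}
We use the following result of Thorup and Zwick~\cite[Theorem~3.1]{TZ01}. For $1\le m\le n$, one can find in expected polynomial time a set $C$ of $O(m\log n)$ vertices such that, for every $y$, at most $4n/m$ vertices $x$ satisfy $d(x,y)<d(x,C)$.

\emph{Construction.}
Note that $n^{1/k}\le2^\kappa\le\min(n,4n^{1/k})$. Let $C_0=V$. For $1\le i\le\kappa$, let $C_i$ be the set obtained for $m=n/2^i$, and put
\[
B_i(x)=\{y\in V : d(x,y)<d(x,C_i)\}.
\]
Each vertex lies in at most $4\cdot2^i$ of the balls $B_i(x)$. Call a pair $(u,v)$ \emph{close} if, for some $1\le i\le\kappa$, we have $v\in B_i(u)$, or $u\in B_i(v)$, or $B_i(u)\cap B_{\kappa+1-i}(v)\ne\emptyset$. There are $O(\kappa n2^\kappa)$ close pairs, and we keep their distances in a dictionary.

For each $0\le i\le\kappa$, apply Lemma~\ref{lem:hierarchy} with $C=C_i$ and $K=2\ell\cdot2^\kappa$. Denote the sets by $A_{i,j}$, store the levels $0,\dots,k-2$, and let $\est_i$ be the resulting estimate. Finally, store a table of all distances between $A_{i,k-2}$ and $C_{\kappa-i}$. The size of this table is at most
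\[
2^{-\kappa(k-2)}\,|C_i|\,|C_{\kappa-i}|=O\big(2^{-\kappa(k-1)}n^2\log^2n\big)=O\big(n^{1+1/k}\log^2n\big).
\]
The total space is $\Ot(n^{1+1/k})$.

\emph{Query.}
A close pair is answered exactly. For any other pair, we return the minimum of all $\est_i(u,v)$ and all values $d(x,c)+d(c,c')+d(c',y)$. Here $0\le i\le\kappa$ and $\{x,y\}=\{u,v\}$, while $c$ is the pivot of $x$ in $A_{i,k-2}$ and $c'$ is the pivot of $y$ in $C_{\kappa-i}$, provided that they exist. This takes time $O(k\kappa)=O(\log n)$. The answer $\widehat d$ is at least $d(u,v)$.

\emph{A bound in terms of the radii.}
Let $R$ be a $u$-$v$-path of weight $D$. We must show
\begin{equation}
\label{eq:goal}
\widehat d\le(2k-1)D-\frac{2\tail_\kappa(R)}{\kappa+1}.
\end{equation}
The right-hand side is at least $D$, so we may assume that $(u,v)$ is not close. Put $a_i=d(u,C_i)$ and $b_i=d(v,C_i)$. Then $a_0=b_0=0$, and all $a_i$ and $b_i$ are at most $D$.

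Fix $i$ and apply Lemma~\ref{lem:swap} up to $k-2$ times, starting from $d(u,A_{i,0})=a_i$. If the first alternative ever occurs, then $\widehat d\le2a_i+(2k-3)D$. Otherwise, an endpoint $x$ satisfies $d(x,A_{i,k-2})\le a_i+(k-2)D$, where $x=u$ for even $k$ and $x=v$ for odd $k$. Let $y$ be the other endpoint. By the triangle inequality, the table gives $\widehat d\le2d(x,A_{i,k-2})+D+2d(y,C_{\kappa-i})$. The same argument can be started from $v$. So, for every $0\le i\le\kappa$,
\begin{equation}
\label{eq:radii}
\widehat d\le(2k-3)D+2\cdot
\begin{cases}
a_i+b_{\kappa-i}&\text{if $k$ is even,}\\
\min(a_i+a_{\kappa-i},\ b_i+b_{\kappa-i})&\text{if $k$ is odd.}
\end{cases}
\end{equation}
The choice $i=0$ gives $\widehat d\le(2k-1)D$. We may thus assume $\tail_\kappa(R)>0$.

\emph{The radii along $R$.}
The \emph{position} of a vertex of $R$ is the weight of the subpath from $u$ to it. We claim that, for each $1\le i\le\kappa$, there is an edge $e_i$ of $R$ whose endpoints have positions $\pi_i^-<\pi_i^+$ with
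\[
a_i\le\pi_i^+\qquad\text{and}\qquad b_{\kappa+1-i}\le D-\pi_i^- .
\]
If $a_i=0$, take the first edge of $R$. Otherwise, take the edge with $\pi_i^-<a_i\le\pi_i^+$. Its endpoint at position $\pi_i^-$ lies in $B_i(u)$ and hence not in $B_{\kappa+1-i}(v)$, which proves the claim. Setting $\pi_0^+=0$ and $\pi_{\kappa+1}^-=D$, we obtain
\begin{equation}
\label{eq:gaps}
a_i+b_{\kappa-i}\le D-(\pi_{i+1}^--\pi_i^+)\qquad\text{for all }0\le i\le\kappa .
\end{equation}

\emph{Even $k$.}
Let $e$ be an edge of $R$ other than $e_1,\dots,e_\kappa$, with endpoints at positions $\pi^-<\pi^+$. Let $i\in\{0,\dots,\kappa\}$ be the largest index with $\pi_i^+\le\pi^-$. Either $i=\kappa$ or $e_{i+1}$ comes after $e$ on $R$. In both cases, $\pi^+\le\pi_{i+1}^-$. The non-empty ones among the $\kappa+1$ ranges $[\pi_i^+,\pi_{i+1}^-]$ thus cover all but at most $\kappa$ edges of $R$. One of them has length at least $\tail_\kappa(R)/(\kappa+1)$. For this index, \eqref{eq:radii} and~\eqref{eq:gaps} imply~\eqref{eq:goal}.

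\emph{Odd $k$.}
Here $H$ is unweighted. So $\pi_i^+-\pi_i^-=1$ for $1\le i\le\kappa$, and $\tail_\kappa(R)=D-\kappa$. Summing~\eqref{eq:gaps} gives
\[
\sum_{i=0}^\kappa(a_i+b_i)\le(\kappa+1)D-(D-\kappa).
\]
The $2(\kappa+1)$ numbers $a_i+a_{\kappa-i}$ and $b_i+b_{\kappa-i}$ add up to twice the left-hand side. One of them is therefore at most $D-\tail_\kappa(R)/(\kappa+1)$, and~\eqref{eq:radii} again implies~\eqref{eq:goal}.
\end{proof}

Since $k$ and $\kappa$ are $O(\log n)$, applying Theorem~\ref{thm:lossless} to this oracle gives overhead $(f\log n)^{O(f)}$ and query time $O(f^3(f+\log n)\log^4n)$. This proves part~(iii) and completes the proof of Theorem~\ref{thm:main}.

\end{document}
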